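\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}[section]
\newtheorem{introdef}[introthm]{Definition}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sign}{sign}

\title[NON-ORIENTABLE FREE BOUNDARY MINIMAL SURFACES IN $\BB^3$]{THE MÖBIUS BAND IS THE ONLY SURFACE WITH NO FREE BOUNDARY MINIMAL IMMERSION IN THE UNIT THREE-BALL}
\author{Claude}
\date{Autonomous unpublished manuscript}

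\begin{document}

\begin{abstract}
We prove that every compact connected surface with boundary other than the Möbius band, orientable or not, admits a free boundary minimal immersion in the Euclidean ball $\BB^3$. The non-existence theorem of C. Toro is therefore the only topological restriction. The same classification holds in every geodesic ball of $\mathbb{H}^3$ and $\mathbb{S}^3$.
\end{abstract}

\maketitle

\section{Introduction}
\noindent We determine which surfaces can be minimally immersed in the closed unit ball
\[
\BB^3=\{x\in\RR^3 : |x|\leq 1\}
\]
so as to meet its boundary at a right angle. All surfaces are compact and connected, with non-empty boundary.

\begin{introdef}
A smooth immersion $Y:\Sigma\to\BB^3$ is a free boundary minimal immersion if
\begin{itemize}
\item[(i)] its mean curvature vanishes,
\item[(ii)] $Y^{-1}(\partial\BB^3)=\partial\Sigma$, and
\item[(iii)] it meets $\partial\BB^3$ orthogonally along $\partial\Sigma$.
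\end{itemize}
It is primitive if it does not factor through a covering map $\Sigma\to\Sigma'$ of degree greater than one.
\end{introdef}

\noindent No branch points are allowed. The classical examples are the equatorial disk, which by J. Nitsche \cite{Nitsche} is the only one of its topological type, and the critical catenoid. Further embedded examples were obtained by eigenvalue optimization \cite{FS}, by gluing \cite{FPZ,KL,KW} and by min-max theory \cite{Ketover,CFS}. The orientable case was completed by M. Karpukhin, R. Kusner, P. McGrath and D. Stern \cite[Theorem 1.2]{KKMS}, who embedded every orientable surface. Immersed non-rotational annuli were found by I. Fernández, L. Hauswirth and P. Mira \cite{FHM} and, independently, by N. Kapouleas and P. McGrath \cite{KM}.

\medskip\noindent A non-orientable surface cannot be properly embedded in $\BB^3$, and the results about immersions have been negative. Answering a question in \cite{FHM}, C. Toro \cite{Toro} proved that there is no free boundary minimal Möbius band in $\BB^3$, even with branch points. More recently \cite{Toro2} he looked for non-orientable examples among the pieces of complete minimal surfaces of finite total curvature, and found further obstructions to that approach. Free boundary minimal Möbius bands do exist in $\BB^4$ \cite{FS}, in four-dimensional spherical caps \cite{Spezia} and in toroids \cite{Schulz}. To our knowledge, however, not a single non-orientable example in $\BB^3$ was known.

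\medskip\noindent\textbf{Problem.} \textit{Which non-orientable surfaces admit a free boundary minimal immersion in $\BB^3$?}

\medskip\noindent We give the complete answer.

\begin{introthm}\label{thm:A}
A surface admits a free boundary minimal immersion in $\BB^3$ if and only if it is not a Möbius band.
\end{introthm}

\noindent The ``only if'' part is the theorem of \cite{Toro}. The new part comes from the following stronger statement.

\begin{introthm}\label{thm:B}
Every surface with negative Euler characteristic admits a sequence of primitive free boundary minimal immersions in $\BB^3$ whose areas tend to infinity.
\end{introthm}

\noindent In particular the Klein bottle with one hole and the projective plane with two holes each occur in infinitely many non-congruent ways. Also, the compactness theorem of A. Fraser and M. Li \cite{FL} for embedded surfaces fails for primitive immersions in every topological type with negative Euler characteristic.

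\medskip\noindent Our surfaces consist of many equatorial disks joined by small half-catenoidal bridges at the boundary. Most of the disks carry two bridges and form long chains, which add no topology. Along a chain the normals of the disks trace a geodesic of $\mathbb{S}^2$, and the chains meet in threes at disks carrying three bridges. Each bridge reverses the normal, so a cycle with an odd number of bridges makes the surface non-orientable. Such cycles become possible because a disk with three bridges may carry them on different sides.

\medskip\noindent The closest earlier work is \cite{KM}, where one closed chain of this kind is constructed and reflections reduce the problem to half a disk and part of one bridge. Half-catenoidal boundary bridges also appear in \cite{FPZ,KW}. Assembling long chains along a balanced graph, and solving the equation modulo finitely many obstructions, are ideas of N. Kapouleas \cite{Kap90,Kap91}, and the use of conserved torques goes back to \cite{KKS}. Here we impose no symmetry, so the number of obstructions tends to infinity. We use conservation of torque to prevent errors from accumulating along the chains, and for this reason rough estimates on each bridge suffice. The method also applies in the other space forms.

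\begin{introthm}\label{thm:C}
Theorems \ref{thm:A} and \ref{thm:B} remain true if $\BB^3$ is replaced by any geodesic ball of $\mathbb{H}^3$, or by any geodesic ball of $\mathbb{S}^3$ of radius less than $\pi$.
\end{introthm}

\noindent The plan of the paper is the following. Section \ref{sec:2} collects facts about torques and Jacobi fields. In Section \ref{sec:3} we join disks along an arbitrary graph and reduce the minimal surface equation to a finite-dimensional problem. In Section \ref{sec:4} we solve that problem, identify the topology, and prove Theorems \ref{thm:A} and \ref{thm:B}. Section \ref{sec:5} contains the proof of Theorem \ref{thm:C}.

\section{Generalities about free boundary surfaces}\label{sec:2}

\subsection{Perturbations}
For an immersion $X:M\to\RR^3$ we write $\nu$ for a local unit normal, $\mu$ for the outward unit conormal and $A$ for the second fundamental form, and we define $H$ by $\Delta X=H\nu$. Since $M$ may be one-sided, $H$ and the functions $w$ below are sections of the normal line bundle: they change sign with $\nu$.

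We call $X$ \emph{orthogonal} if $|X|=1$ and $\mu=X$ along $\partial M$. For such $X$ and small $w$ put
\[
X_w=\frac{X+w\nu}{\sqrt{1+w^2}},
\]
and let $\nu_w$ be the unit normal of $X_w$ close to $\nu$. Since $\ip{X}{\nu}=0$ on $\partial M$, the map $X_w$ sends $\partial M$ into $\partial\BB^3$. It is orthogonal exactly when $\ip{X_w}{\nu_w}=0$ on $\partial M$. The derivatives at $w=0$ of $H(X_w)$ and of $\ip{X_w}{\nu_w}|_{\partial M}$ are
\[
Lw=\Delta w+|A|^2w,\qquad Bw=w-\partial_\mu w .
\]

\subsection{The torque}
Let $Y:M\to\BB^3$ be an orthogonal immersion. Consider an arc $\beta\subset M$ joining two points of $\partial M$, with a chosen unit conormal $\mu$. Its \emph{torque} is the vector $T(\beta)=\int_\beta Y\times\mu$, the integral being taken with respect to arc length. Suppose that $U\subset M$ is cut out by disjoint arcs $\beta_j$, with conormals pointing out of $U$. As $\Div(Y\times\nabla Y)=Y\times\Delta Y$, and $Y\times\mu=0$ on $\partial M$, we have
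\begin{equation}\label{eq:torque}
\sum_jT(\beta_j)=\int_U H\,Y\times\nu .
\end{equation}

\begin{lem}\label{lem:flat}
Let $\beta$ be parametrized by $[0,\pi]$ with $|Y'|\leq1$, and let $n$ be a unit vector. If $|\ip{Y}{n}|+|\ip{Y'}{n}|+|\nu-n|\leq a$ along $\beta$, then $|\ip{T(\beta)}{n}|\leq Ca^2$, where $C$ is an absolute constant.
\end{lem}
\begin{proof}
Up to sign, $\ip{T(\beta)}{n}$ is the integral over $[0,\pi]$ of
\[
\ip{Y\times(Y'\times\nu)}{n}=\ip{Y}{\nu}\ip{Y'}{n}-\ip{Y}{Y'}\ip{\nu}{n}=-\ip{Y}{Y'}+O(a^2).
\]
The integral of $\ip{Y}{Y'}$ vanishes, because $|Y|=1$ at both end points.
\end{proof}

\subsection{Jacobi fields on the models}
On the strip $\RR\times[0,\pi]$, with coordinates $(s,\alpha)$, the \emph{standard half-catenoid} is $(\cosh s\cos\alpha,\cosh s\sin\alpha,s)$. Its Jacobi operator is $\sech^2s\,(\partial_s^2+\partial_\alpha^2+2\sech^2s)$. We shall impose the conditions
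\begin{equation}\label{eq:waist}
\int_0^\pi w(0,\alpha)\,d\alpha=\int_0^\pi \partial_sw(0,\alpha)\,d\alpha=\int_0^\pi w(0,\alpha)\cos\alpha\,d\alpha=0 .
\end{equation}

\begin{lem}\label{lem:models}
\begin{itemize}
\item[(a)] On an equatorial disk, the solutions of $Lw=0$, $Bw=0$ are the linear functions $\ip{b}{\cdot}$.
\item[(b)] Let $w$ be a function on the strip with $\partial_\alpha w=0$ on the boundary, satisfying \eqref{eq:waist} and $|w|\leq C(\cosh s)^{1/2}$. Suppose that
\[
(\partial_s^2+\partial_\alpha^2+2\sech^2s)w=\phi(s)\cos\alpha,
\]
where $\phi$ has compact support and does not change sign. Then $\phi=0$ and $w=0$.
\item[(c)] A harmonic function on the strip with $\partial_\alpha w=0$ on the boundary and $|w|\leq C\ee^{s/2}$ is zero.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) follows from Fourier series, since $B$ multiplies the harmonic polynomials of degree $k$ by $1-k$.

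For (b) and (c) write $w=\sum_{k\geq0} w_k(s)\cos k\alpha$. In (b), $w_0$ solves a homogeneous second order equation with zero initial data, so $w_0=0$. For $k\geq2$, $w_k$ is a combination of $(k\pm\tanh s)\ee^{\mp ks}$, and the growth bound forces $w_k=0$. For $k=1$ the homogeneous solutions are $\sech s$ and $\sinh s+s\sech s$. Multiply the equation for $w_1$ by $\sech s$ and integrate. The boundary terms vanish by the growth bound, so $\int\phi\sech s=0$ and $\phi=0$. Then $w_1$ is a multiple of $\sech s$ with $w_1(0)=0$, and so $w_1=0$.

In (c), $w_0$ is affine and the other $w_k$ are combinations of $\ee^{\pm ks}$. No non-zero function of these forms is $O(\ee^{s/2})$ on all of $\RR$.
\end{proof}

\section{Disks joined by bridges}\label{sec:3}
\noindent Throughout this section $\delta>0$ is sufficiently small, and
\[
\eta=|\log\delta|^{-1/2},\qquad \eps=\eta^2\delta .
\]
The constants $C$, those in $O(\cdot)$, and the required smallness of $\delta$ do not depend on the configuration or on the parameters introduced below. In particular they do not depend on the number of disks.

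\subsection{The approximate solution}
\begin{defn}
A \emph{$\delta$-configuration} is a finite connected directed graph $\Gamma$, without loops or multiple edges and with all valences $2$ or $3$, together with a unit vector $N_i$ for each vertex $i$, such that:
\begin{itemize}
\item[(i)] for each edge $e=(i,j)$, the angle $2h_e$ between $N_i$ and $N_j$ satisfies $\delta/2\leq h_e\leq2\delta$;
\item[(ii)] the vectors $q_e=(N_i-N_j)/|N_i-N_j|$ satisfy $|q_e-q_{e'}|\geq1/2$ whenever $e\neq e'$ share a vertex.
\end{itemize}
\end{defn}

Let $D_i=\BB^3\cap N_i^\perp$. We join $D_i$ to $D_j$ near $q_e$; note that reversing the edge moves the bridge to the antipodal point. Fix $e=(i,j)$ and drop it from the notation. Put
\begin{gather*}
n=\frac{N_i+N_j}{|N_i+N_j|},\qquad \xi=q\times n,\\
q(t)=\cos t\;q+\sin t\;n,\qquad n(t)=\cos t\;n-\sin t\;q .
\end{gather*}
Then $N_i=n(-h)$, $N_j=n(h)$ and $N_i\times N_j=\sin(2h)\,\xi$. Near $q$ we use the coordinates
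\[
\Psi(x,y,t)=\ee^{-y}\big(\cos x\;q(t)+\sin x\;\xi\big),
\]
in which the Euclidean metric is $\ee^{-2y}(dx^2+dy^2+\cos^2x\,dt^2)$. The ball is $\{y\geq0\}$, and each level set of $t$ lies in the plane $n(t)^\perp$. Thus $D_i$ and $D_j$ are given by $t=-h$ and $t=h$.

The bridge depends on three \emph{parameters}
\[
(m^+,m^-,\theta)\in\mathcal{Q}:=[-\eta\delta,\eta\delta]^2\times[-\eta,\eta].
\]
They determine a number $t_0$ and a small number $\tau>0$ by
\begin{equation}\label{eq:tau}
t_0\pm\frac{\tau}{\cos\theta}\log\frac2\tau=\pm h+m^\pm,\qquad\text{whence}\qquad \tau=\frac{h}{\delta}\,\eps\,(1+O(\eta)).
\end{equation}
Fix a smooth function $\zeta(r)$ equal to $1$ for $r\leq1/10$ and to $0$ for $r\geq1/6$. The \emph{bridge} is parametrized by $(s,\alpha)$, with $0\leq\alpha\leq\pi$ and $r:=\tau\cosh s\leq1/5$, through
\begin{gather*}
x=\theta+r\cos\alpha,\qquad y=r\sin\alpha,\\
t=\zeta(r)\Big(t_0+\frac{\tau s}{\cos\theta}\Big)+(1-\zeta(r))\sign(s)\,h .
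\end{gather*}
By \eqref{eq:tau}, its half $\pm s>0$ is the graph $t=u^\pm(x,y)$ of
\begin{equation}\label{eq:graph}
u^\pm=\pm h+\zeta(r)\Big(m^\pm\pm\frac{\tau}{\cos\theta}\log\frac{r+\sqrt{r^2-\tau^2}}{2}\Big),
\end{equation}
where $r^2=(x-\theta)^2+y^2$. It coincides with $D_i$ or $D_j$ where $r\geq1/6$.

In each $D_i$ the half-disks $\{r\leq1/5\}$ of the different edges are disjoint by (ii), and they miss $\{|X|\leq1/2\}$. Removing them from the disjoint union of the $D_i$ and inserting the bridges, we obtain a surface $M$ and a smooth immersion $X:M\to\BB^3$. It is orthogonal, because $t$ does not depend on $\alpha$.

Set $\rho=r$ on the bridges and $\rho=1/5$ elsewhere, so that $\rho\geq\eps/C$. The following properties are read off from the formulas.
\begin{itemize}
\item[(G1)] Each $z\in M$ has a chart of fixed size in which $\rho/\rho(z)$ is bounded above and below, and in which $\rho(z)^{-1}(X-X(z))$ has uniformly bounded derivatives of each order and a uniformly non-degenerate differential. On the bridges we use the coordinates $(s,\alpha)$.
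\item[(G2)] Let $p=\Psi(\theta,0,t_0)$. Use the orthonormal frame given by the directions of $\partial_x,\partial_y,\partial_t$ at $p$; its last two vectors are $-p$ and $n(t_0)$. On each bounded range of $s$, the map $\tau^{-1}(X-p)$ differs from the standard half-catenoid by $O(\eps)$ in each $C^k$.
\item[(G3)] As $\delta\to0$, the part of $M$ over $D_i$ becomes smoothly close to $D_i$ away from the points $q_e$. Near points where $\rho\to0$ and $\rho/\tau\to\infty$, the surface rescaled by $1/\rho$ converges to a flat punctured half-plane, on which $(|s|,\alpha)$ become logarithmic polar coordinates.
\end{itemize}
Let $\|w\|_{k,\gamma}$ be the supremum over $z$ of $\rho(z)^{-\gamma}$ times the $C^{k,1/2}$ norm of $w$ in the chart at $z$. We use the same notation for functions on $\partial M$.

On $D_i$ and on $D_j$, the function $\varphi_e=\ee^{-y}\cos x$ is the restriction of a linear function, it is positive at $r=0$, and $B(\zeta\varphi_e)=0$. Define
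\[
\omega_e^\pm=\Delta(\zeta\varphi_e)=\ee^{2y}(\partial_x^2+\partial_y^2)(\zeta\varphi_e)
\]
on the half $\pm s>0$ of the bridge, with respect to the normal pointing towards increasing $t$, and extend it by zero. It is supported in $\{1/10\leq r\leq1/6\}$.

\begin{lem}\label{lem:error}
$\big\|H(X)-\sum_{e,\pm}m_e^\pm\omega_e^\pm\big\|_{0,-3/2}\leq C\eps$.
\end{lem}
\begin{proof}
We have $H=0$ off the bridges. Each estimate below also holds for the derivatives in the charts of (G1). For $|s|\leq2$, (G2) gives $H=O(1)$, which suffices.

A graph $t=u(x,y)$ has area $\int\ee^{-2y}\sqrt{1+\cos^2x\,|\nabla u|^2}\,dx\,dy$. Hence its mean curvature is
\begin{equation}\label{eq:H}
H=\frac{\ee^{3y}}{\cos x}\Div\mathcal{V}(x,y,\nabla u),\qquad \mathcal{V}(x,y,P)=\frac{\ee^{-2y}\cos^2x\;P}{\sqrt{1+\cos^2x\,|P|^2}},
\end{equation}
with $\Div$ and $\nabla$ taken in the $(x,y)$-plane.

Where $|s|\geq1$ and $r\leq1/10$, the function $u^\pm\cos\theta$ describes a Euclidean catenoid, so $\Div\mathcal{V}(\theta,0,\nabla u^\pm)=0$. There $\nabla u^\pm=O(\tau/r)$, and therefore
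\[
\mathcal{V}(x,y,\nabla u^\pm)-\mathcal{V}(\theta,0,\nabla u^\pm)=O(\tau).
\]
It follows that $H=O(\tau/r)=O(\eps\rho^{-3/2})$.

Where $1/10\leq r\leq1/5$ we have $u^\pm=\pm h+m^\pm\zeta+O(\eps)$. As $\varphi_e$ is harmonic, the linear part of \eqref{eq:H} is $u\mapsto\Delta(\varphi_eu)$, and the remaining part is $O(\delta^3)$. So $H=m^\pm\omega_e^\pm+O(\eps)$ there.
\end{proof}

\subsection{The linear problem}
Fix a smooth even function $\psi\geq0$, supported in $(-1,1)$ and equal to $1$ near $0$. On the bridge $e$ put $\omega_e=\tau^{-3/2}\psi(s)\cos\alpha$, with respect to the normal which at $s=0$ points towards increasing $r$. For $b_i\in N_i^\perp$ put $\omega_i[b_i]=\psi(2|X|)\ip{b_i}{X}$ on the flat part of $D_i$, with respect to $N_i$. Extend these functions by zero. For real numbers $c_e^\pm$, $d_e$ and vectors $b_i\in N_i^\perp$ write
\[
\omega(c,d,b)=\sum_{e,\pm}c_e^\pm\omega_e^\pm+\sum_ed_e\omega_e+\sum_i\omega_i[b_i].
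\]
The summands have disjoint supports, and $\|\omega(c,d,b)\|_{0,-3/2}$ is at most $C$ times the largest coefficient.

Let $\mathcal{X}$ be the space of all $U=(w,c,d,b)$ such that $w\in C^{2,1/2}$ satisfies \eqref{eq:waist} on every bridge and has zero gradient at the center of every disk. We give it the norm
\[
\|U\|=\|w\|_{2,1/2}+\max|c_e^\pm|+\max|d_e|+\max|b_i| .
\]

\begin{prop}\label{prop:linear}
The map $\mathcal{L}U=(Lw-\omega(c,d,b),Bw)$ is an isomorphism from $\mathcal{X}$ onto $C^{0,1/2}(M)\times C^{1,1/2}(\partial M)$, and
\[
\|U\|\leq C\big(\|Lw-\omega(c,d,b)\|_{0,-3/2}+\|Bw\|_{1,-1/2}\big).
\]
\end{prop}
\begin{proof}
The boundary problem $(L,B)$ is Fredholm of index zero. We have added three unknowns and three independent constraints for each edge, and two of each for each vertex. So $\mathcal{L}$ has index zero, and it suffices to prove the estimate.

If the estimate fails, there is a sequence of configurations and parameters with $\delta\to0$, and elements with $\|U\|=1$ for which the right-hand side tends to zero. We pass to subsequences freely.

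\emph{Step 1: the disks.} Choose any vertex $i$ in each term of the sequence, and rotate so that $D_i$ is a fixed disk $D$. The two or three points $q_e$ converge to distinct points of $\partial D$. Away from them $w$ converges in $C^2$ to a function $w_\infty$ with $|w_\infty|+\rho|\nabla w_\infty|\leq C\rho^{1/2}$ and
\[
\Delta w_\infty=\sum_e c_e\Delta(\zeta\varphi_e)+\omega_i[b],\qquad Bw_\infty=0,\qquad\nabla w_\infty(0)=0 .
\]
Here $c_e$ and $b$ are the limits of the coefficients belonging to $D_i$.

By these bounds $v=w_\infty-\sum c_e\zeta\varphi_e$ is a weak solution, hence a smooth solution, of $\Delta v=\omega_i[b]$, $Bv=0$ on all of $D$. Green's formula with the function $\ip{b}{\cdot}$ gives $\int\psi(2|X|)\ip{b}{X}^2=0$, so $b=0$. By Lemma \ref{lem:models}(a) $v$ is linear, and $\nabla v(0)=0$ gives $v=0$. Since $w_\infty$ tends to zero at the punctures, $c_e=0$ and $w_\infty=0$.

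As the vertices were arbitrary, $\max|b_i|$, $\max|c_e^\pm|$ and $\sup_{\{\rho\geq a\}}|w|$ tend to zero for each fixed $a>0$.

\emph{Step 2: the bridges.} Choose any edge $e$ in each term. By (G2), $\tau^{-1/2}w$ converges to a function as in Lemma \ref{lem:models}(b), with $\phi=(\lim d_e)\,\psi(s)\cosh^2s$. Hence $\max|d_e|\to0$, and $\rho^{-1/2}|w|\to0$ uniformly on each bounded range of $s$ on all bridges.

\emph{Step 3: the intermediate regions.} Suppose that $\rho^{-1/2}|w|$ stays away from zero at points $z$. By Steps 1 and 2, $\rho(z)\to0$ and $\rho(z)/\tau\to\infty$. By (G3), in the coordinates $(|s|-|s(z)|,\alpha)$ the functions $\rho(z)^{-1/2}w$ converge to a non-zero function as in Lemma \ref{lem:models}(c), which is impossible. Thus $\sup\rho^{-1/2}|w|\to0$.

By (G1), the Schauder estimates give
\[
\|w\|_{2,1/2}\leq C\big(\sup\rho^{-1/2}|w|+\|Lw\|_{0,-3/2}+\|Bw\|_{1,-1/2}\big).
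\]
So $\|U\|\to0$, a contradiction.
\end{proof}

\subsection{The nonlinear problem}
\begin{prop}\label{prop:nonlinear}
For each $\delta$-configuration and each choice of parameters there is $U=(w,c,d,b)\in\mathcal{X}$, with $\|U\|\leq C\eps$, such that $Y=X_w$ is a smooth orthogonal immersion, $|Y|<1$ in the interior of $M$, and
\begin{equation}\label{eq:HY}
H(Y)=\omega(m+c,d,b).
\end{equation}
For fixed $\delta$ and $\Gamma$, the solution depends continuously on the vectors $N_i$ and on the parameters, with $Y$ varying continuously in $C^2$.
\end{prop}
\begin{proof}
Write $H(X_w)=H(X)+Lw+Q_1(w)$ and $\ip{X_w}{\nu_w}=Bw+Q_2(w)$. By (G1), in the chart at $z$ the quantities $\rho(z)H(X_w)$ and $\ip{X_w}{\nu_w}$ are smooth functions of the point and of the $2$-jet, respectively the $1$-jet, of $w/\rho(z)$. Their derivatives are uniformly bounded as long as these jets are small.

The jets have size at most $C\eps^{-1/2}\|w\|_{2,1/2}$. So if $w$ and $\tilde w$ have norm at most $\eps^{3/4}$, Taylor's formula gives
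\begin{multline*}
\|Q_1(w)-Q_1(\tilde w)\|_{0,-3/2}+\|Q_2(w)-Q_2(\tilde w)\|_{1,-1/2}\\
\leq C\eps^{-1/2}\big(\|w\|_{2,1/2}+\|\tilde w\|_{2,1/2}\big)\|w-\tilde w\|_{2,1/2}.
\end{multline*}
Equation \eqref{eq:HY} and the boundary condition together read
\[
U=-\mathcal{L}^{-1}\big(H(X)-\omega(m,0,0)+Q_1(w),\,Q_2(w)\big).
\]
By Lemma \ref{lem:error} and Proposition \ref{prop:linear}, the right-hand side maps the ball $\|U\|\leq\eps^{3/4}$ into the ball $\|U\|\leq C\eps$, with Lipschitz constant at most $C\eps^{1/4}$. It therefore has a unique fixed point in the first ball, and $w$ is smooth by elliptic regularity.

For nearby data we can identify the surfaces $M$ so that $X$, the functions $\omega$ and the constraints vary smoothly. By the Arzelà--Ascoli theorem, the solutions for a convergent sequence of data subconverge in $C^2$ to a solution of norm at most $C\eps$. Uniqueness then gives the continuity.

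Finally, $\ip{X}{\nu}=0$ off the bridges. On a bridge $\ip{X}{\nu}$ has bounded derivatives in $(s,\alpha)$ and vanishes for $\alpha=0,\pi$. Hence $|\ip{X}{\nu}|\leq C\sin\alpha\leq C\rho^{-1}(1-|X|^2)$. As $|w|/\rho\leq C\eps^{1/2}$, the quantity
\[
(1+w^2)(1-|Y|^2)=1-|X|^2-2w\ip{X}{\nu}
\]
is positive in the interior.
\end{proof}

\subsection{The obstructions as torques}
For $e=(i,j)$ let $T_e^\pm$ be the torque of the arc $\{s=\pm1\}$ of $Y$, with conormal pointing towards increasing $s$. Put
\[
F_{ij}=-F_{ji}=\frac{T_e^+}{\pi\eps},\qquad S_i=\sum_{j\text{ adjacent to }i}F_{ij}.
\]
By antisymmetry, $\sum_iS_i=0$.

\begin{prop}\label{prop:reduction}
\begin{itemize}
\item[(a)] $F_{ij}=\dfrac{N_i\times N_j}{2\delta}+O(\eta)$.
\item[(b)] There are numbers $\hat\theta_e$, depending continuously on the vectors $N_i$ and the parameters, such that $(-c_e^+,-c_e^-,\hat\theta_e)\in\mathcal{Q}$, and such that $\hat\theta_e=\theta_e$ implies $d_e=0$.
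\item[(c)] Suppose that $m+c=0$ and $d=0$. Then for every vertex $i$,
\begin{equation}\label{eq:cone}
|\ip{S_i}{N_i}|\leq\tfrac12|S_i| .
\end{equation}
If in addition all $S_i$ vanish, then $Y$ is a free boundary minimal immersion.
\end{itemize}
\end{prop}
\begin{proof}
(a) For $|s|\leq2$ we have $w=O(\eps^{3/2})$ in $C^2$. So $\tau^{-1}(Y-p)$ is within $O(\eps^{1/2})$ of the standard half-catenoid there. On the latter, the integral of the conormal over $\{s=\pm1\}$ is $(0,\pm2\sinh1,\pi)$. Since the second vector of the frame in (G2) is $-p$,
\begin{equation}\label{eq:T}
T^\pm=\pi\tau\,p\times n(t_0)+O(\eps^{3/2})=\pi\tau\big(\cos\theta\;\xi-\sin\theta\;q(t_0)\big)+O(\eps^{3/2}).
\end{equation}
Together with \eqref{eq:tau} and $|\theta|\leq\eta$, this proves (a).

(b) First, $|c_e^\pm|\leq C\eps\leq\eta\delta$. Next put $h'=h+(m^+-m^-)/2$ and
\[
n^\pm=n(\pm h+m^\pm)=n(t_0\pm h').
\]
Since $H(Y)=0$ where $|s|\geq1$ and $r\leq1/10$, identity \eqref{eq:torque} allows us to compute $T^\pm$ on the arc $\{r=1/20,\ \pm s>0\}$. By \eqref{eq:graph} and the bound on $w$, near this arc $Y$ is within $O(\eps)$, in $C^1$, of a parametrization of the plane $(n^\pm)^\perp$. Lemma \ref{lem:flat} gives $\ip{T^\pm}{n^\pm}=O(\eps^2)$.

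As $n^+-n^-=-2\sin h'\,q(t_0)$, we obtain from \eqref{eq:T}
\begin{align*}
\ip{T^+-T^-}{n^+}&=-\ip{T^-}{n^+-n^-}+O(\eps^2)\\
&=-2\pi\tau\sin h'\sin\theta+O(\delta\eps^{3/2}+\eps^2).
\end{align*}
Define
\[
\hat\theta=\theta+\frac{\ip{T^+-T^-}{n^+}}{2\pi\tau\sin h'} .
\]
The denominator is comparable to $\eps\delta$. Hence $\hat\theta=\theta-\sin\theta+O(\eta^2)=O(\eta^2)$, and so $|\hat\theta|\leq\eta$.

On the other hand, \eqref{eq:torque} gives $T^+-T^-=d_e\int\omega_e\,Y\times\nu_w$. The vector $n(t_0)\times p$ is, up to sign, the first vector of the frame in (G2). So $\ip{Y\times\nu_w}{n^+}=\pm\cos\alpha\sech s+O(\eps^{1/2})$ for $|s|\leq1$, and
\[
\ip{T^+-T^-}{n^+}=\pm d_e\,\tau^{1/2}\Big(\iint\psi(s)\cosh s\,\cos^2\alpha\;ds\,d\alpha+O(\eps^{1/2})\Big).
\]
This vanishes only if $d_e=0$.

(c) Now $Y$ is minimal on the bridges, so $T_e^+=T_e^-$. Apply \eqref{eq:torque} to the piece of $M$ which contains the flat part of $D_i$ and is cut out by the nearest arcs $\{|s|=1\}$. We get
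\[
\pi\eps S_i=\int\omega_i[b_i]\,Y\times\nu_w=C_0\,b_i\times N_i+O(\eps|b_i|),
\]
where $C_0>0$ depends only on $\psi$. Since $b_i\perp N_i$, this proves \eqref{eq:cone} and shows that $S_i=0$ forces $b_i=0$. If all $b_i$ vanish, then $H(Y)=0$ by \eqref{eq:HY}.
\end{proof}

\section{Free boundary minimal surfaces of prescribed topology}\label{sec:4}

\subsection{Nets}
Let $N_*=(0,0,1)$. Vectors orthogonal to $N_*$ are called horizontal.

\begin{defn}
A \emph{signed net} is a finite connected graph $G$, possibly with multiple edges, with the following data.
\begin{itemize}
\item[(i)] Each vertex is either \emph{northern} or \emph{southern}, and each edge joins a northern vertex to a southern one.
\item[(ii)] Each edge $E$ carries a horizontal unit vector $a_E$. The vectors of the edges at any vertex are either three vectors at mutual angles $2\pi/3$, or two opposite vectors.
\item[(iii)] Each edge $E$ carries a sign $\sigma(v,E)=\pm1$ at each of its end points $v$. At any vertex $v$ the points $-\sigma(v,E)a_E$ are distinct.
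\end{itemize}
\end{defn}

The last condition is automatic at trivalent vertices. At bivalent vertices it says that the two signs agree.

A signed net determines a surface $\Sigma(G,\sigma)$ as follows. For each vertex $v$ take a copy of the horizontal unit disk, oriented by $N_*$ if $v$ is northern and by $-N_*$ if $v$ is southern. For each edge $E$, with end points $u$ and $v$, attach a band at the points $-\sigma(u,E)a_E$ and $-\sigma(v,E)a_E$ of the two disks. The orientations of these disks are to extend over the band if and only if $\sigma(u,E)\sigma(v,E)=1$.

\begin{ex}\label{ex:nets}
Let $G$ have two vertices, joined by three edges. If all signs are positive, $\Sigma(G,\sigma)$ is a pair of pants. The signs $(+,+,+)$ at one vertex and $(+,+,-)$ at the other give the Klein bottle with one hole. The signs $(+,-,+)$ and $(+,-,-)$ give the projective plane with two holes. Two vertices joined by two edges, with all signs positive, give the annulus.
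\end{ex}

\begin{rem}
If all vertices are bivalent, the product of all the signs is $1$, so $\Sigma(G,\sigma)$ is an annulus. In agreement with \cite{Toro}, the Möbius band never arises.
\end{rem}

\begin{prop}\label{prop:topology}
Every surface $\Sigma$ with $\chi(\Sigma)<0$ is diffeomorphic to $\Sigma(G,\sigma)$ for a signed net whose vertices are all trivalent.
\end{prop}
\begin{proof}
Call a graph \emph{admissible} if it is connected, bipartite and trivalent, and its edges are colored $1,2,3$ with all three colors at each vertex. We first show that $\Sigma$ is a thickening of an admissible graph, that is, a union of one disk for each vertex and one band for each edge.

Each of the four surfaces with $\chi=-1$ is an annulus with one band attached. So it is a thickening of the admissible graph with two vertices.

Next let $g\geq2$. The fundamental group of the torus with one hole is free on two generators, whose commutator is the boundary. Let them act on $\mathbb{Z}/(2g-1)$ by $j\mapsto j+1$ and $j\mapsto-j$. The commutator acts by $j\mapsto j\pm2$, which is a single cycle. The associated covering surface thus has connected boundary and Euler characteristic $1-2g$, so it has genus $g$. It is a thickening of the lifted graph, which is admissible.

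Finally, replace an edge of an admissible graph by a path consisting of a single edge, a double edge and a single edge. The new graph is again admissible. The double edge can be thickened to an annulus or to a Möbius band, with both neighboring bands attached to the same boundary circle. In this way we can add to the surface a hole or a cross-cap. By the classification of surfaces, we reach every $\Sigma$ with $\chi(\Sigma)<0$.

Now let $\Sigma$ be a thickening of an admissible graph $G$. Fix horizontal unit vectors $a_1,a_2,a_3$ at mutual angles $2\pi/3$, and assign them to the edges by color. If three signs $\sigma_1,\sigma_2,\sigma_3$ are not all equal, the cyclic order of the points $-\sigma_ja_j$ is opposite to that of the points $a_j$. In particular it is the same for all such triples of signs. Orient each vertex disk of $\Sigma$ so that its three bands appear in the cyclic order which such signs would produce in $\Sigma(G,\sigma)$. Put $o_E=1$ if the orientations extend over the band $E$, and $o_E=-1$ otherwise.

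It remains to find signs, not all equal at any vertex, whose product along each edge $E$ is $o_E$. On the edges of color $1$ choose any signs with the right product. At each northern vertex give the edge of color $2$ the sign opposite to that of the edge of color $1$. At each southern vertex do the same with the edge of color $3$. Every edge of color $2$ or $3$ now has exactly one sign, and $o_E$ determines the other.

The surfaces $\Sigma$ and $\Sigma(G,\sigma)$ have the same cyclic orders and the same twisted bands, so they are diffeomorphic.
\end{proof}

\subsection{Balancing the chains}
Fix a signed net $G$ with $|G|$ edges. From now on constants may depend on $G$. Let $l$ be a large integer and put $\delta=\pi/(2l)$. For each edge $E$, with northern end $u$ and southern end $v$, choose an integer $l_E$ with
\begin{equation}\label{eq:lengths}
l\leq l_E\leq l+2|G|,\qquad(-1)^{l_E}=\sigma(u,E)\sigma(v,E).
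\end{equation}
Let $\Gamma$ be obtained from $G$ by subdividing each $E$ into a \emph{chain} of $l_E$ edges, with vertices $(E,0)=u,\ (E,1),\dots,(E,l_E)=v$. Direct the edges of each chain alternately, so that the edge at $u$ points away from $u$ if and only if $\sigma(u,E)=1$. By \eqref{eq:lengths}, the same rule then holds at $v$.

\begin{thm}\label{thm:balance}
For all large $l$ there are a $\delta$-configuration on $\Gamma$ and parameters for which $Y:M\to\BB^3$ is a free boundary minimal immersion. Moreover $M$ is diffeomorphic to $\Sigma(G,\sigma)$, and $\tau_e=\eps(1+O(\sqrt\eta))$ for all edges $e$.
\end{thm}
\begin{proof}
\emph{Step 1: the configurations.} For each $E$ consider the meridian
\[
\gamma_E(s)=\cos s\;N_*+\sin s\;a_E,\qquad 0\leq s\leq\pi,
\]
and put $\xi_E=\gamma_E\times\gamma_E'=N_*\times a_E$. At each vertex of $G$ the vectors $\xi_E$ add up to zero. When $E$ is understood, we write $\gamma_k$ and $\gamma'_k$ for the values at $s=k\pi/l_E$.

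The unknown $Z$ consists of a vector $\Lambda_E\in\RR^3$ for each edge of $G$, and a vector
\[
V_{(E,k)}=f_k\gamma'_k+g_k\xi_E\in\gamma_k^\perp
\]
for each vertex of $\Gamma$. Thus each vertex $v$ of $G$ carries a single horizontal vector $V_v$. To remove the rotations, we fix a vertex $u_0$ and an edge $E_0$ of $G$ and require
\begin{equation}\label{eq:gauge}
V_{u_0}=0,\qquad\ip{\Lambda_{E_0}}{a_{E_0}}=0 .
\end{equation}
Put $f'_k=(f_{k+1}-f_k)l_E/\pi$, and define $g'_k$ in the same way. Let $\|Z\|$ be the largest of all the numbers $|\Lambda_E|,|f_k|,|g_k|,|f'_k|,|g'_k|$.

For $\|Z\|\leq\sqrt\eta$ define
\[
N_{(E,k)}=\frac{\gamma_k+V_{(E,k)}}{|\gamma_k+V_{(E,k)}|}.
\]
Then $N_{(E,k+1)}-N_{(E,k)}=2\delta(\gamma'_k+O(\sqrt\eta))$, so $h_e=\delta(1+O(\sqrt\eta))$. At an inner vertex of a chain both edges point inwards or both point outwards, so the two points $q_e$ are nearly antipodal. At a vertex $v$ of $G$ they are $-\sigma(v,E)a_E+O(\sqrt\eta)$. Hence we have a $\delta$-configuration, and \eqref{eq:tau} gives the claim about $\tau_e$.

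When continued across the bridge $(i,j)$, the normal $N_i$ becomes $-N_j$. So the orientations of the two end disks of a chain extend over it exactly when $l_E$ is even. Therefore $M$ is diffeomorphic to $\Sigma(G,\sigma)$.

Up to terms of order $\delta^2$, the increment of $\gamma_k+V_{(E,k)}$ from $k$ to $k+1$ is $2\delta\big((1+f'_k)\gamma'_k+g'_k\xi_E-f_k\gamma_k\big)$. Let $F_{E,k}$ denote $F_{ij}$ for $i=(E,k)$ and $j=(E,k+1)$. Taking the cross product and using Proposition \ref{prop:reduction}(a), we find
\begin{equation}\label{eq:expansion}
F_{E,k}-\xi_E=\Phi_{E,k}(Z)+O(\eta),\qquad\Phi_{E,k}(Z):=f'_k\xi_E-g'_k\gamma'_k-g_k\gamma_k ,
\end{equation}
uniformly in $Z$ and in the parameters.

\emph{Step 2: the equations.} For an array of vectors $P=(P_{E,k})$, $0\leq k<l_E$, let $\mathcal{R}(P,\Lambda)$ be the list of the following quantities:
\begin{itemize}
\item[(R1)] the components of $P_{E,k}-\Lambda_E$ along $\xi_E$ and $\gamma'_k$, for all $E$ and $k$;
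\item[(R2)] $\ip{P_{E,0}-\Lambda_E}{N_*}$, for all $E\neq E_0$;
\item[(R3)] for each vertex $v\neq u_0$ of $G$, the horizontal part of $\sum_{E\ni v}P_{E,0}$ if $v$ is northern, or of $\sum_{E\ni v}P_{E,l_E-1}$ if $v$ is southern.
\end{itemize}
We measure this list in the maximum norm, and we shall solve $\mathcal{R}(F-\xi,\Lambda)=0$. By \eqref{eq:expansion},
\begin{equation}\label{eq:AZ}
\mathcal{R}(F-\xi,\Lambda)=\mathcal{A}Z+O(\eta),\qquad\mathcal{A}Z:=\mathcal{R}(\Phi(Z),\Lambda).
\end{equation}
If $G$ has $J$ vertices, the domain and the target of the linear map $\mathcal{A}$ both have dimension $2J+2\sum l_E+|G|-3$.

\emph{Step 3: $\mathcal{A}$ has a uniformly bounded inverse.} Otherwise there is a sequence with $l\to\infty$, $\|Z\|=1$ and $\mathcal{A}Z\to0$. Along a subsequence the vectors $\Lambda_E$ converge, and the piecewise linear interpolations of $f_k$ and $g_k$ converge uniformly to functions $f_E,g_E$ on $[0,\pi]$. By (R1) the difference quotients also converge uniformly. So the limit is not zero, and
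\[
f_E'=\ip{\Lambda_E}{\xi_E},\qquad g_E=\kappa_E-\ip{\Lambda_E}{\gamma_E}
\]
for some constants $\kappa_E$. The limit of $\Phi$ is $\Lambda_E-\kappa_E\gamma_E$. By (R2), $\kappa_E=0$ for $E\neq E_0$.

Write the horizontal part of $\Lambda_E$ as $\alpha_E\xi_E+\beta_Ea_E$. By (R3) these parts add up to zero at each vertex $v\neq u_0$. They do so at $u_0$ as well, because the total over the northern vertices equals the total over the southern ones. Rotating by a right angle, we get
\begin{equation}\label{eq:vertex}
\sum_{E\ni v}(\alpha_Ea_E-\beta_E\xi_E)=0\qquad\text{at every vertex }v .
\end{equation}

If $E$ goes from the northern vertex $u$ to the southern vertex $v$, then
\[
V_u=f_E(0)a_E+g_E(0)\xi_E,\qquad V_v=-f_E(\pi)a_E+g_E(\pi)\xi_E .
\]
Put $W_u=V_u$ at northern vertices and $W_v=-V_v$ at southern ones. It follows that
\begin{equation}\label{eq:W}
W_v-W_u=\pi\alpha_Ea_E-2\kappa_E\xi_E .
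\end{equation}
Take the product of \eqref{eq:W} with $\alpha_Ea_E-\beta_E\xi_E$ and sum over $E$. The left-hand side vanishes by \eqref{eq:vertex}, so
\[
0=\pi\sum_E\alpha_E^2+2\kappa_{E_0}\beta_{E_0}.
\]
Since $\beta_{E_0}=0$ by \eqref{eq:gauge}, all $\alpha_E$ vanish. Now \eqref{eq:vertex} says that the numbers $\beta_E$ at each vertex are equal. As $G$ is connected, they all vanish.

Next take the product of \eqref{eq:W} with $\xi_E$ and sum over $E$. Since $\sum_{E\ni v}\xi_E=0$, this gives $\kappa_{E_0}=0$. Hence $W$ is constant, and it is zero by \eqref{eq:gauge}. Finally $0=g_E(0)=-\ip{\Lambda_E}{N_*}$. So $\Lambda_E$, $f_E$ and $g_E$ all vanish, a contradiction.

\emph{Step 4: a fixed point.} On the compact convex set $\{\|Z\|\leq\sqrt\eta\}\times\prod_e\mathcal{Q}$ consider the continuous map
\[
\big(Z,(m_e^+,m_e^-,\theta_e)_e\big)\longmapsto\big(Z-\mathcal{A}^{-1}\mathcal{R}(F-\xi,\Lambda),\,(-c_e^+,-c_e^-,\hat\theta_e)_e\big).
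\]
By \eqref{eq:AZ} and Step 3, its first component has norm at most $C\eta\leq\sqrt\eta$. With Proposition \ref{prop:reduction}(b), this shows that the set is mapped into itself. At a fixed point, given by Brouwer's theorem, we have
\[
m+c=0,\qquad d=0,\qquad\mathcal{R}(F-\xi,\Lambda)=0 .
\]
In particular \eqref{eq:cone} holds, so no $S_i$ can be a non-zero vector nearly parallel to $\pm N_i$.

\emph{Step 5: all $S_i$ vanish.} By (R1) there are numbers $\lambda_k=\lambda_{E,k}$ with $F_{E,k}=\xi_E+\Lambda_E+\lambda_k\gamma_k$. Thus
\[
S_{(E,k)}=\lambda_k\gamma_k-\lambda_{k-1}\gamma_{k-1}\qquad(0<k<l_E).
\]
If $\lambda_k\lambda_{k-1}\leq0$ and the two numbers are not both zero, this vector is non-zero and nearly parallel to $\pm N_{(E,k)}$, which is excluded. So along each chain the $\lambda_k$ are all zero, all positive or all negative. For $E\neq E_0$ they are all zero by (R2).

At a vertex $v\neq u_0$ of $G$ the vector $S_v$ is vertical by (R3), and so it vanishes by \eqref{eq:cone}. Only $u_0$ and the inner vertices of the chain $E_0$ remain. On that chain, $\sum_iS_i=0$ yields
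\[
S_{u_0}=-\sum_{0<k<l_{E_0}}S_{(E_0,k)}=\lambda_0N_*-\lambda_{l_{E_0}-1}\gamma_{l_{E_0}-1}.
\]
Here $\gamma_{l_{E_0}-1}$ is close to $-N_*$. If the $\lambda_k$ were all positive or all negative, $S_{u_0}$ would be non-zero and nearly vertical, contrary to \eqref{eq:cone}. Hence they vanish, and so does every $S_i$. Proposition \ref{prop:reduction}(c) completes the proof.
\end{proof}

\begin{prop}\label{prop:primitive}
Suppose that $G$ is trivalent and that the numbers $l_E$ are pairwise distinct. Then for large $l$ the immersion of Theorem \ref{thm:balance} is primitive.
\end{prop}
\begin{proof}
Let $A$ be the second fundamental form of $Y$. By (G1) and the bound on $w$ we have $|A|\leq C/\rho$. So $\eps|A|<1$ outside a bounded range of $s$ on the bridges. On that range $\tau^{-1}(Y-p)$ converges to the standard half-catenoid as $l\to\infty$, and the convergence is smooth by elliptic regularity. Hence $\eps|A|\to\sqrt2\sech^2s$ in $C^1$ there.

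It follows that $\{\eps|A|=1\}$ is a regular level set consisting of two arcs across each bridge. It cuts $M$ into closed topological disks: one with $\eps|A|\leq1$ for each vertex of $\Gamma$, and one with $\eps|A|\geq1$ for each edge.

Suppose that $Y=Y'\circ\Pi$ for a covering map $\Pi:M\to M'$. Then $|A|$ descends to $M'$ and cuts it in the same manner. Each piece of $M$ covers a piece of $M'$, and it does so with degree one because its Euler characteristic is $1$. So $\Pi$ induces a covering of graphs $\Gamma\to\Gamma'$ of degree $\deg\Pi$.

A covering of graphs preserves valences. Hence the preimage of a chain joining trivalent vertices of $\Gamma'$ consists of $\deg\Pi$ chains of $\Gamma$, all of the same length. The lengths $l_E$ being distinct, $\deg\Pi=1$.
\end{proof}

\subsection{The Main Theorem}
We can now assemble the results.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:topology}, the surface is $\Sigma(G,\sigma)$ for a trivalent signed net. For each large $l$ choose pairwise distinct integers $l_E$ satisfying \eqref{eq:lengths}. Theorem \ref{thm:balance} and Proposition \ref{prop:primitive} give a primitive free boundary minimal immersion of the surface. It contains a nearly flat disk of radius $1/2$ for each vertex of $\Gamma$, so its area tends to infinity with $l$.
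\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The only surfaces with $\chi\geq0$ are the disk, the annulus and the Möbius band. The first two are realized by the equatorial disk and the critical catenoid. The third admits no free boundary minimal immersion in $\BB^3$, by \cite[Theorem 1.3]{Toro}; we recall the argument in Section \ref{sec:5}. All other surfaces are covered by Theorem \ref{thm:B}.
\end{proof}

\section{Application to space forms}\label{sec:5}

\subsection{Geodesic balls}
Up to scaling, each ball in Theorem \ref{thm:C} is isometric to $\BB^3$ with the metric $\Omega\,|dx|^2$, where
\[
\Omega(x)=\Big(\frac{1+K}{1+K|x|^2}\Big)^2,\qquad K>-1 .
\]
Angles are the Euclidean ones, and $\Omega=1$ on $\partial\BB^3$. In terms of Euclidean quantities the area is $\int\Omega$, and an immersion is minimal if and only if
\[
H_\Omega:=H-\ip{\nabla\log\Omega}{\nu}=0 .
\]

\begin{proof}[Proof of Theorem \ref{thm:C}]
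\emph{Existence.} We fix $K$, let the constants depend on it, and repeat Sections \ref{sec:2}--\ref{sec:4} with the same immersions $X$ and $X_w$, replacing $H$ by $H_\Omega$. The equation enters at the following four places.

(1) \emph{The linearization.} The operator $B$ is unchanged, and $L$ becomes
\[
L_\Omega w=\Delta w+|A|^2w+\ip{\nabla\log\Omega}{\nabla w}-\nabla^2\log\Omega(\nu,\nu)\,w .
\]
The new terms are of lower order and have bounded coefficients. They disappear in the limits of Steps 2 and 3 of Proposition \ref{prop:linear}. The estimate for $Q_1$ still holds, since the new term in $H_\Omega$ is a smooth function of the position and the normal.

(2) \emph{The disk.} On an equatorial disk,
\[
L_\Omega w=\Delta w-\frac{4K}{1+K|x|^2}\big(\ip{x}{\nabla w}-w\big).
\]
This operator is symmetric for the measure $\Omega\,dx$, and it annihilates linear functions. We check Lemma \ref{lem:models}(a) by separating variables, with $R=|x|$. The regular radial solution is $1-KR^2$, and $B(1-KR^2)=1+K\neq0$. The regular solutions of angular frequency $1$ are linear. For a solution of frequency $k\geq2$, write its radial factor as $R\,v(R)$. Then
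\[
(\Omega R^3v')'=(k^2-1)\,\Omega R\,v,\qquad v'(1)=0 .
\]
Multiplying by $v$ and integrating gives $v=0$. So Step 1 of Proposition \ref{prop:linear} holds, with $L_\Omega$ in place of $\Delta$, with $\omega_e^\pm:=L_\Omega(\zeta\varphi_e)$, and with Green's formula taken for $\Omega\,dx$.

(3) \emph{The error.} In the coordinates $\Psi$, the function $\Omega$ depends only on $y$. Formula \eqref{eq:H} becomes
\[
H_\Omega=\frac{\ee^{3y}}{\Omega\cos x}\Div\big(\Omega\,\mathcal{V}(x,y,\nabla u)\big),
\]
whose linear part is $L_\Omega(\varphi_eu)$. Also $H_\Omega=O(1)$ for $|s|\leq2$. The proof of Lemma \ref{lem:error} applies with $\Omega\mathcal{V}$ in place of $\mathcal{V}$.

(4) \emph{The torque.} Define $T(\beta)=\int_\beta\Omega\,Y\times\mu$. Since $\nabla\Omega$ is radial, $\Div(\Omega\,Y\times\nabla Y)=\Omega H_\Omega\,Y\times\nu$, which replaces \eqref{eq:torque}. Lemma \ref{lem:flat} holds because $\Omega\ip{Y}{Y'}$ is the derivative of a function of $|Y|$. In Proposition \ref{prop:reduction} we have $\Omega=1+O(\eps)$ for $|s|\leq2$, and only the value of $C_0>0$ changes.

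Section \ref{sec:4} uses nothing else, apart from elliptic regularity. This proves the analogue of Theorem \ref{thm:B}. The disk is realized by an equatorial disk, and the annulus by Theorem \ref{thm:balance} applied to the last net of Example \ref{ex:nets}.

\emph{Non-existence.} The argument is that of \cite{Toro}. A Riemannian Möbius band is conformal to the quotient of a flat cylinder $[-a,a]\times\mathbb{S}^1$ by the involution $I(s,\alpha)=(-s,\alpha+\pi)$. Suppose that it is minimally immersed with free boundary in a geodesic ball of a space form.

Lift the immersion to the cylinder, and let $\phi\,dz^2$, with $z=s+i\alpha$, be its Hopf differential. By the Codazzi equation $\phi$ is holomorphic. The boundary of the ball is totally umbilic, so by Joachimsthal's theorem the boundary circles are lines of curvature. Hence $\phi$ is real on the boundary, and therefore constant.

The scalar second fundamental form is then a constant multiple of $ds^2-d\alpha^2$, and so it is invariant under $I$. But $I$ reverses the unit normal, so it also changes the sign of this form. Thus the immersion is totally geodesic. It is then a local diffeomorphism from the Möbius band into a totally geodesic plane or sphere. This is impossible, because those surfaces are orientable.
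\end{proof}

\end{document}
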